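\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\eps}{\varepsilon}
\title{Two-Edge Connectivity Below $6/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the 2-edge-connected spanning subgraph (2-ECSS) problem, the task is to select as few edges of a graph as possible so that it stays connected after any single edge fails. We give a deterministic polynomial-time $(\frac{13}{11}+\eps)$-approximation for every $\eps>0$. Here $\frac{13}{11}<1.182$, and the best previous ratio was $\frac{59}{48}+\eps>1.229$.

The algorithm neither computes a 2-edge cover nor glues components. We first show that it essentially suffices to enforce the cut constraints of constant-size vertex sets. We then solve this relaxation by a local search that pays for cut vertices as well as for edges. Such a change of objective is necessary: local search on the number of edges can get stuck at ratio $\frac65$, however large a constant number of edges it may exchange.
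\end{abstract}

\section{Introduction}
Given a 2-edge-connected graph $G$, the 2-ECSS problem asks for a 2-edge-connected spanning subgraph with the fewest edges. It is a basic problem of survivable network design, and it has no PTAS unless $\mathrm P=\mathrm{NP}$~\cite{F98}.

Khuller and Vishkin~\cite{KV94} obtained the ratio $3/2$, which was lowered to $17/12$~\cite{CSS01} and then to $4/3$~\cite{HVV19,SV14}. Garg, Grandoni, and Jabal Ameli~\cite{GGJ23} went below $4/3$, and Kobayashi and Noguchi~\cite{KN23} reached $13/10+\eps$. The Pac-Man gluing of Garg, Hommelsheim, and Lindermayr~\cite{GHL24} gave $5/4+\eps$. The ratios $5/4$~\cite{B25} and $5/4-10^{-6}$~\cite{HLL26} followed. The current record, $59/48+\eps$, combines the work of Jabal Ameli~\cite{JA26} with a PTAS of Noguchi and Terao~\cite{NT26} for 2-matchings without triangles and squares.

The recent algorithms all start from a 2-edge cover without very short cycles and pay for connecting its components. This approach meets a natural obstacle at $6/5$. A 5-cycle that pays for one extra edge already has this ratio, and excluding 5-cycles as well is NP-hard~\cite{CP80}.

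\subsection{Our Result}
\begin{theorem}\label{thm:main}
For every $\eps>0$, the 2-ECSS problem has a deterministic polynomial-time $(\frac{13}{11}+\eps)$-approximation algorithm.
\end{theorem}

The algorithm is a local search. Its plain form faces the same obstacle.

\begin{proposition}\label{prop:barrier}
For every $t$, some graph has a 2-ECSS with $\frac65\opt$ edges that cannot be improved by changing at most $t$ edges.
\end{proposition}

\subsection{Our Techniques}
The first step removes all constant-size vertex cuts with two large sides. This possibility was pointed out in~\cite{GHL24}, where no use for it was found. We show that without such cuts, a subgraph with few disjoint violated cuts can be repaired at negligible cost. Hence only small vertex sets need to be constrained.

The second step is a local search for this relaxation. The example behind Proposition~\ref{prop:barrier} consists of 5-cycles hanging at cut vertices, so we charge almost one edge for each small hanging set.

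In the analysis, we move the local optimum towards an optimal solution without changing its cost, until almost no such move is left. This device is taken from Noguchi and Terao~\cite{NT26}, who use it for 2-matchings. We then cut the solution into \emph{chains} along its 2-vertex cuts and prove two inequalities. The first says that replacing a whole piece by optimal edges does not help, so many optimal edges run \emph{between} pieces. The second is a discharging argument, based on rotations in the style of P\'osa~\cite{P76}, showing that many optimal edges run \emph{inside} pieces. Their sum gives $13/11$.

\subsection{Additional Related Work}
Local search with a modified objective was studied by Khanna et al.~\cite{KMSV98}. It underlies the $8/7$-approximation for $(1,2)$-TSP~\cite{BK06} and the $(3/2+\eps)$-approximation for weighted tree augmentation~\cite{TZ22}. For weighted 2-ECSS, the ratio $2$ of~\cite{KV94} was recently improved when costs have bounded aspect ratio~\cite{HK26}.

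\subsection{Organization of the Paper}
Section~\ref{sec:red} contains the reduction and derives Theorem~\ref{thm:main} from a guarantee for the relaxation. Section~\ref{sec:ls} presents the local search. Sections~\ref{sec:chains} and~\ref{sec:dis} prove the two inequalities. Three technical lemmas are proved in the appendix.

\section{Preliminaries}
We identify spanning subgraphs with their edge sets and abbreviate 2-edge-connected by 2EC. An edge \emph{leaves} a vertex set if exactly one of its ends is in the set. By splitting at cut vertices and deleting loops and parallel edges (see~\cite[Appendix A]{GHL24}), we may assume that $G$ is simple. With $n=|V(G)|$, we have $\opt\ge n$, and every minimal 2-ECSS has at most $2n$ edges. We assume that $1/\eps$ is an integer and at least $2$. The notation $O(\cdot)$ hides only absolute constants.

A nonempty proper vertex subset is \emph{deficient} in $H$ if at most one edge of $H$ leaves it. Let $\df(H)$ be the largest number of pairwise disjoint deficient sets.

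\section{Reduction to Subgraphs with Few Deficient Sets}\label{sec:red}
The following lemma is the core of the paper.

\begin{lemma}\label{lem:relax}
For all $\eps,\gamma>0$, there is a deterministic polynomial-time algorithm that, given a simple 2EC graph, computes a spanning subgraph $H$ with $\df(H)\le\gamma n$ and $|H|\le\frac{13}{11}\opt+O(\eps n)$.
\end{lemma}

Let $s=2/\eps^2$ and $s'=s^2/\eps$. A \emph{large cut} is a set $X$ of at most $s$ vertices such that $G-X$ has two components with at least $s'$ vertices each.

\begin{lemma}\label{lem:repair}
Let $\gamma=\eps/(4(1+2s'+1/\eps))$. If $G$ is 2EC and has no large cut, then any $H$ with $\df(H)\le\gamma n$ can be made 2EC in polynomial time by adding $O(\eps n)$ edges.
\end{lemma}
\begin{proof}
Connect $H$ with at most $\gamma n$ edges, and let $T$ be the tree of its 2EC components. While an edge of $G$ joins nodes of $T$ at distance more than $1/\eps$, add it. This happens at most $\eps n$ times. If $T$ now has at most $\eps n$ nodes, then $\eps n$ further edges suffice.

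Suppose that $T$ has more nodes. It has at most $\gamma n$ leaves, so all but $2\gamma n$ nodes lie on at most $2\gamma n$ paths of degree-2 nodes. Discard $s'$ nodes at both ends of each path, and cut the rest into windows of $1/\eps$ consecutive nodes. We get at least $\eps^2n/2$ windows, so one of them contains at most $s$ vertices. No edge of $G$ jumps over this window. Its vertices therefore form a large cut, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ has no large cut, apply Lemmas~\ref{lem:relax} and~\ref{lem:repair}. Otherwise, take an inclusion-minimal large cut $X$. Every vertex of $X$ has neighbors in both large components. Let $V_1$ be one of them, and let $V_2=V\setminus(V_1\cup X)$. We recurse on the graphs $G_i$ obtained from $G[V_i\cup X]$ by making $X$ a clique. These are simple and 2EC.

The optimal edges with an end in $V_i$, the clique, and at most one more edge form a 2-ECSS of $G_i$. Hence $\opt(G_1)+\opt(G_2)\le\opt(G)+s^2$.

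Given solutions for $G_1$ and $G_2$, delete their edges inside $X$. For each $i$, add at most $s$ edges so that the chosen edges with an end in $V_i$ connect $V_i\cup X$. The union is 2EC: if an edge on side $i$ fails, each vertex of $V_i$ still reaches $X$, and the other side connects $X$. Thus a split loses $O(s^2)$ edges.

The sum of $|V(G')|-s$ over the current graphs $G'$ never increases. So the recursion ends with at most $2n/s'$ graphs, having at most $2n$ vertices in total. We obtain $\frac{13}{11}\opt+O(\eps n)$ edges, and rescaling $\eps$ finishes the proof.
\end{proof}

\section{Local Search}\label{sec:ls}
Choose integer constants
\[
1/\eps,\ 1/\gamma\ \ll\ \lambda\ \ll\ \Delta_1\ \ll\ \Delta_2\ \ll\ \Delta\ \ll\ k\ \ll\ K\ \ll\ M\ \ll\ t,
\]
each sufficiently large in terms of the earlier ones. Instances with $n\le M$ are solved exactly.

\subsection{The Algorithm}
We first compute a vertex set $Z_0$, starting from $\emptyset$. A vertex outside $Z_0$ is \emph{covered} if it has two neighbors in $Z_0$. While some vertex outside $Z_0$ has $\Delta_1$ uncovered neighbors outside $Z_0$, we add it. Then $|Z_0|\le2n/\Delta_1$.

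A \emph{solution} is a spanning subgraph $H$ together with a set $Z\supseteq Z_0$ of \emph{roots}. A vertex set is \emph{free} if it is nonempty, contains no root, and is connected in $H$. Its \emph{boundary} $\partial S$ consists of its non-root neighbors in $H$ and its $H$-edges to roots. A free set is \emph{pendant} if $|\partial S|=1$, and \emph{small} if it has at most $k$ vertices. A solution is \emph{feasible} if
\begin{itemize}
\item[(F1)] every non-root has degree at most $\Delta$,
\item[(F2)] no small free set is deficient, and
\item[(F3)] every component without a root has more than $M$ vertices.
\end{itemize}
With $\pi$ the number of small pendant sets, the cost of a solution is
\[
\Phi=|H|+(1-\eps)\pi+\lambda|Z|.
\]
An \emph{exchange of size $j$} changes at most $j$ edges and adds at most $j$ roots. It is \emph{improving} if it keeps the solution feasible and lowers $\Phi$.

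We start with a minimal 2-ECSS, rooting $Z_0$ and the vertices of degree above $\Delta$. This has $\Phi\le5n$. We then apply improving exchanges of size $t$ as long as possible. Each gains at least $\eps$, so the running time is polynomial.

\begin{lemma}\label{lem:local}
The final solution satisfies $|H|\le\frac{13}{11}\opt+O(\eps n)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:relax}]
A deficient set contains a connected deficient set, which has a root or more than $k$ vertices. Hence $\df(H)\le5n/\lambda+n/k\le\gamma n$. Now apply Lemma~\ref{lem:local}.
\end{proof}

The next proof shows why $\Phi$ contains the term $\pi$.

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Take a 4-regular graph of girth above $t$ that is the union of two Hamiltonian cycles $C_1,C_2$. A large random 4-regular graph has both properties with positive probability~\cite{KW01,W99}. Replace each vertex by a 5-cycle $ubcde$. The edges of $C_1$ join the vertices $u$. The edges of $C_2$ join each $d$ to the next $c$. The paths $cbued$ and $C_2$ form a Hamiltonian cycle, while the 5-cycles and $C_1$ form a 2-ECSS with $\frac65\opt$ edges.

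Suppose that an exchange adds $a$ edges of $C_2$, forming $j$ paths. It can delete $cd$ only at inner vertices of these paths, so at most $a-j$ times. It can delete an edge of $C_1$ only if both ends lie on the paths, so at most $j$ times, by the girth bound. All other edges are forced.
\end{proof}

It remains to prove Lemma~\ref{lem:local}. From now on, $(H,Z)$ is the final solution.

\subsection{A Reference Solution of Bounded Degree}
\begin{lemma}\label{lem:ref}
There are a subgraph $H^*$ with $|H^*|\le\opt$ and a nonempty set of $O(\eps n/\lambda)$ \emph{bad} vertices with the following properties. Every non-root has degree at most $\Delta$ in $H\cup H^*$. Moreover,
\begin{equation}\label{eq:cut}
\text{at least two edges of $H^*$ leave every nonempty set without roots and bad vertices.}
\end{equation}
\end{lemma}
\begin{proof}
Start with an optimal 2-ECSS, and declare one arbitrary vertex bad. Declare bad the at most $4n/\Delta_2$ non-roots of degree above $\Delta_2$, and delete their edges. Consider the other end $z$ of a deleted edge, if it is neither a root nor one of these vertices. If $z$ is covered, give it a new edge to $Z_0$, unless it already has two. Otherwise declare it bad. This preserves~\eqref{eq:cut} and creates $O(n\Delta_1/\Delta_2)$ bad vertices.

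Next, take the $O(n/\Delta)$ non-roots of $H$-degree above $\Delta-\Delta_2$. Delete their $H^*$-edges, and declare them and the other ends of these edges bad. This creates $O(n\Delta_2/\Delta)$ further bad vertices.
\end{proof}

Non-roots that are not bad are \emph{good}. Edges of $H\setminus H^*$ are \emph{red}, edges of $H^*\setminus H$ are \emph{blue}, and edges of $H\cap H^*$ are \emph{common}. We write $\deg^*$ for degrees in $H^*$. For the analysis, we replace each root by one root for each incident edge of $H\cup H^*$. All degrees are then at most $\Delta$, and $\partial S$ is simply the neighborhood of $S$.

By~\eqref{eq:cut} and Robbins' theorem~\cite{R39}, we can orient $H^*$ so that every nonempty set of good vertices has both an incoming and an outgoing edge. Consider the maximal paths of $H^*$ whose inner vertices are good and have $\deg^*=2$. Along each, in its direction, assign the edge weights $1/\eps,1/\eps-1,\dots,1$ periodically. The at most $\eps n$ vertices where the weight jumps up are \emph{seams}. Red edges have weight $2/\eps+1$.

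\subsection{Moving Towards the Reference Solution}
A \emph{step} replaces one or two edges by equally many edges of $H^*$, all within distance $K+2$ of each other. It must preserve feasibility, not increase $\Phi$, and decrease the total weight. Distances are measured in $U=H\cup H^*$.

\begin{lemma}\label{lem:norm}
There is a feasible $H'\subseteq U$ with $|H'|=|H|$ such that no exchange of size $10\Delta M$ within $U$ improves $(H',Z)$, and at most $\eps n$ edges occur in steps available at $H'$.
\end{lemma}
\begin{proof}
All subgraphs of $U$ satisfy (F1). For an exchange applied to a feasible solution, feasibility and the change in $\Phi$ depend only on the solution within distance $M+2$ of the changed edges and new roots.

Proceed in rounds. In each round, apply a maximal family of available steps at mutual distance more than $5M$. The total weight is $O(n/\eps)$, so one of the first $J$ rounds has $O(n/(\eps J))$ steps. Let $H'$ be the solution before that round. Every step available at $H'$ lies within distance $5M$ of a step of that round. For a sufficiently large constant $J$, the last claim follows.

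Suppose that some exchange of size $10\Delta M$ improves $H'$. Select it. Then go backwards through the rounds, selecting each step within distance $5M$ of something already selected. The number of selected steps is bounded in terms of $\Delta,M,J$. Apply them to $H$ in their original order, followed by the exchange. Each sees the same surroundings as before. The result is an improving exchange of size at most $t$ for $H$, a contradiction.
\end{proof}

We replace $H$ by $H'$ and update the colors. Let $R$ and $B$ be the sets of red and blue edges, so that $|H|-|H^*|=|R|-|B|$.

\section{Chains}\label{sec:chains}
\subsection{The Decomposition}
Choose one \emph{base} vertex in each component without a root. A \emph{leaf} is an inclusion-minimal pendant set that has more than $k$ vertices and no base. Its neighbor is an \emph{anchor}. Leaves are disjoint, so there are at most $n/k$ anchors.

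A free set is \emph{weak} if it has at most $K+k$ vertices, at most two neighbors, and contains no base or anchor. A \emph{hub} is a vertex that lies in no weak set. In particular, roots, bases, and anchors are hubs. Let $\hat H$ be $H$ together with a clique on the hubs and four dummy vertices. This graph is connected. Every block of $\hat H$ other than the one containing the clique \emph{hangs} at a cut vertex, its \emph{top}.

The \emph{site} $\hat v$ consists of $v$ and the components of $\hat H-v$ that avoid the clique. Let $h(v)$ be the number of these components. Each is pendant. If it is not small, it contains a leaf but no anchor, so it is that leaf. Thus these components are all small unless $v$ is an anchor.

By Tutte's theorem~\cite{T66} (see also~\cite{DT96}), a 2-connected graph is glued together from cycles, bonds, and 3-connected graphs along virtual edges. The parts form a tree in which no two cycles are adjacent. We root the tree of the main block at the part containing the clique. For a hanging block with top $v$, we root it at a bond or 3-connected part containing $v$, if there is one. Otherwise $v$ has degree two in the block, and we root it at the cycle containing $v$.

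A cycle part, with everything below it, is a \emph{chain}. Its \emph{poles} $p,q$ are the ends of the virtual edge to its parent. A cycle at the root is a \emph{closed} chain, with $p=q=v$. A chain is a sequence of at least two \emph{elements} leading from $p$ to $q$. Each is an edge or a \emph{bead}, which is a 2-connected subgraph with two poles of its own. Consecutive elements share a \emph{joint}. A first or last element that is an edge is an \emph{end edge} at the corresponding pole. An edge of $H$ that is not an element of any chain is \emph{loose}.

The \emph{interior} $N^\circ$ of a chain $N$ is the union of the sites of its vertices other than the poles. The interior of a bead is defined likewise. Interiors contain no hubs. We use the following standard properties.
\begin{itemize}
\item[(T1)] A vertex is a joint of at most one chain. Each pole of a maximal chain inside a bead is a pole of that bead or is not a joint.
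\item[(T2)] A closed chain begins and ends with an edge. Any other 2-connected hanging block contains a non-joint other than its top.
\item[(T3)] Deleting a loose edge, or the interior of a non-closed chain $N$, from a 2-connected block leaves it 2-connected. A bead also stays 2-connected if $N$ is properly contained in a chain inside it.
\end{itemize}

We treat a loose edge as a chain with empty interior; in that case $H-N^\circ$ means deleting the edge. A chain is \emph{safe} if
\begin{itemize}
\item $|N^\circ|\le K$,
\item its poles are not anchors and have distance more than $K+k$ from all bases in $H$, and
\item its poles are connected in $H-N^\circ$, where all roots count as connected to each other.
\end{itemize}
The next two lemmas are proved in the appendix.

\begin{lemma}\label{lem:safe}
Only $O(\Delta n/k)$ chains are not safe.
\end{lemma}

\begin{lemma}\label{lem:replace}
Let $N$ be safe. Obtain $H'\subseteq U$ from $H$ by changing only edges with an end in $N^\circ$, or by deleting $N$ if it is a loose edge. Assume that
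\begin{itemize}
\item[(a)] $N^\circ\cup\{q\}$ is connected in $H'$, or
\item[(b)] $N^\circ$ lies neither in a leaf with at most $K+k$ vertices nor in a rootless component with at most $2M$ vertices.
\end{itemize}
Then every set violating (F2) or (F3) in $H'$ lies in $N^\circ$. The number of small pendant sets not contained in $N^\circ$ does not increase.
\end{lemma}

It follows that no loose edge is safe, since deleting it would be improving. Also, \emph{no safe chain consists of just one edge and one bead}: deleting the edge would save $1$ and cost at most $1-\eps$.

\subsection{Replacing Whole Pieces}
Let $h^*(v)$ count the components of $H^*-v$ that are adjacent to $v$ and contain only good vertices.

\begin{lemma}\label{lem:pieces}
There are disjoint vertex sets, called \emph{pieces}, no two adjacent in $H$, such that the interior of each safe chain lies in one piece. If $B_\times$ is the set of blue edges joining different pieces, then
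\begin{equation}\label{eq:global}
|R|+\sum_{v\text{ joint}}h(v)\ \le\ |B|+|B_\times|+\sum_vh^*(v)+O(\eps n).
\end{equation}
\end{lemma}
\begin{proof}
Call a chain or bead \emph{long} if its interior has more than $K$ vertices. In every long chain, mark the joints that are poles of long beads. Mark further joints so that the stretches between marked joints and poles, apart from long beads, have at most $4K$ vertices. A stretch includes the sites of its vertices. Each long bead contains a long chain or is a minimal long bead. Hence $O(\Delta n/k)$ marks suffice, by Lemma~\ref{lem:safe}.

The pieces are the maximal sets among
\begin{itemize}
\item rootless components with at most $2M$ vertices,
\item leaves with at most $K+k$ vertices,
\item the stretches just defined, and
\item interiors of chains that are not long.
\end{itemize}
These sets form a laminar family, and different pieces are nonadjacent. All but $O(\eps n)$ red edges touch a piece. All but $O(\eps n)$ of the pendant sets at joints lie in a piece.

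For a piece $P$, replace all $H$-edges touching $P$ by all $H^*$-edges touching $P$, and root the bad vertices of $P$. Unless $P$ is the interior of a safe chain, also root its at most two neighbors. No set inside $P$ violates (F2) or (F3), by~\eqref{eq:cut}. The pendant sets inside $P$ are now among those counted by $h^*$. Sets not contained in $P$ cause no violation and no increase in $\pi$. This follows from Lemma~\ref{lem:replace}(b) for a safe chain, and is immediate when all neighbors of $P$ are roots.

The exchange is not improving. Sum the resulting inequalities over all pieces. The new roots cost $O(\eps n)$ in total. A blue edge is counted twice only if it is in $B_\times$. Since $\eps\pi=O(\eps n)$, we obtain~\eqref{eq:global}.
\end{proof}

\subsection{Heads}
A joint is \emph{plain} if it lies between two edges, a \emph{port} if it lies between an edge and a bead, and a \emph{hinge} if it lies between two beads. Deleting the edge elements splits $N^\circ$ into \emph{nodes}, numbered $1,\dots,m$ from $p$ to $q$.

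Let $f$ be an edge element and $x$ a joint on it. If $x$ is plain, the \emph{head} of $f$ at $x$ is $\hat x$. If $x$ is a port, let $v$ be the other pole of its bead, called the \emph{inner pole}. The head then consists of $\hat x$, the interior of the bead, and, if $v$ is a joint of $N$, the set $\hat v\setminus\{v\}$. The heads of a node at the edges towards $p$ and $q$ are its \emph{left} and \emph{right} heads. In a hinge-free node, the left head contains everything except the right port, and symmetrically.

Heads have the following \emph{re-attachment property}. Suppose that $f$ is replaced by an edge that starts anywhere in its head and again leads out of the node, so that a chain results. Then no bridge arises inside $N^\circ$, and the number of pendant sets inside $N^\circ$ does not increase. Indeed, the only pendant set that can arise is the bead hanging at $v$. This happens only if the new edge starts in $\hat v\setminus\{v\}$, which destroys a pendant set at $v$.

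A \emph{link} of $N$ is an $H^*$-edge from $N^\circ$ to $N^\circ\cup\{p,q\}$ that is not an end edge and lies neither inside one site nor inside one bead (its interior and poles). For closed chains, edges to the pole are not links. A link to a pole is a \emph{pole link}. Different chains have disjoint sets of links. The \emph{links of a head} are those that leave it and do not end at its inner pole.

Seen from an end edge at $p$, an \emph{exit} is a blue edge from $N^\circ$ to a vertex outside $N^\circ\cup\{q\}$, or outside $N^\circ$ if $N$ is closed.

The \emph{used heads} of a safe chain are the heads of its end edges, and the right heads in part (b) of Lemma~\ref{lem:moves} below, seen from either end. The appendix proves the following.

\begin{lemma}\label{lem:depth}
Each vertex lies in a used head of only $O(\lambda)$ safe chains.
\end{lemma}

A chain is \emph{regular} if it is safe, none of its edge elements occurs in an available step, none of its joints is bad or a seam, and no used head contains a bad vertex. By Lemmas~\ref{lem:ref}, \ref{lem:norm}, \ref{lem:safe}, and~\ref{lem:depth}, all but $O(\eps n)$ chains are regular.

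\begin{lemma}\label{lem:moves}
Let $N$ be regular, and let $e=px$ be an end edge with head $A$. If $e$ is red, then:
\begin{itemize}
\item[(a)] $A$ has no exit, and $N$ is not a path of two edges.
\item[(b)] If a blue link of $A$ ends in the left head of node $j\ge2$, then the right head of node $j-1$ has no exit.
\item[(c)] If a blue link of $A$ joins the right head of node $1$ to the left head of node $2$, then the edge element between these nodes is common and one of its ends is a port.
\end{itemize}
If $e$ is common and $x$ is plain, then:
\begin{itemize}
\item[(d)] No exit starts in $\hat x\setminus\{x\}$. None starts at $x$ if $N$ is closed, or if $\deg^*(x)=2$ and $e$ is directed towards $x$.
\end{itemize}
\end{lemma}
\begin{proof}
Each failure gives a step or an improving exchange. Feasibility and the bound on $\pi$ follow from Lemma~\ref{lem:replace}(a) and the re-attachment property.

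(a) Replace $e$ by the exit. If $N$ is the path $pxq$, then by~\eqref{eq:cut} some blue edge joins $\hat x$ to $q$. As $G$ is simple, it starts in $\hat x\setminus\{x\}$. Replacing $e$ by it creates one pendant set and destroys another.

(b) Delete $e$ and the edge between nodes $j-1$ and $j$, and add the link and the exit. The new chain visits the nodes in the order $j-1,\dots,1,j,\dots,m$. By (a), the exit does not start in $A$. So if both re-attached heads contain the first bead, the exit starts at its inner pole, which keeps its attachment.

(c) Replace the edge element by the link. This is a step if the element is red. If both its ends are plain, the link has an end in a pendant set, since $G$ is simple. Then $\pi$ drops.

(d) Replace $e$ by the exit. In the first two situations a small pendant set disappears. In the last, the weight drops, because $x$ is not a seam.
\end{proof}

\section{Discharging}\label{sec:dis}
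Let $\kappa(v)=1$ if $v$ is good with $\deg^*(v)=3$, and $\kappa(v)=0$ otherwise.

\begin{lemma}\label{lem:dis}
With the first sum taken over non-roots,
\begin{equation}\label{eq:local}
18(|R|-|B|)+4|B_\times|\ \le\ \sum_v(4+\kappa(v))+4\sum_{v\text{ joint}}h(v)+O(\eps n).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Adding four times~\eqref{eq:global} to~\eqref{eq:local} gives
\[
22(|R|-|B|)\le\sum_v\bigl(4+\kappa(v)+4h^*(v)\bigr)+O(\eps n).
\]
For good $v$, condition~\eqref{eq:cut} gives $\deg^*(v)\ge2+2h^*(v)$. Hence the summand of $v$ is at most $2\deg^*(v)$. Bad vertices exceed this by at most $4$, and roots contribute nothing. Thus $22(|H|-|H^*|)\le4|H^*|+O(\eps n)$, as required.
\end{proof}

The rest of this section proves Lemma~\ref{lem:dis}.

\subsection{Charges and Rules}
Let $b(v)$ be the number of blue edges at $v$. Let $c(v)$ and $r(v)$ count the common and red end edges with pole $v$, where a loose edge counts at both its ends. Let $c'(v)$ and $r'(v)$ count the other common and red edges at $v$. These are elements of the chain of which $v$ is a joint.

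We distribute charge as follows.
\begin{itemize}
\item Each non-root gets $4+\kappa(v)$, and each joint gets a further $4h(v)$.
\item Each vertex gets $7$ per incident blue edge and $-9$ per incident red edge.
\item Each blue edge outside $B_\times$ gets $4$.
\item Each bad vertex and each non-regular chain gets a subsidy of $40$.
\end{itemize}
Inequality~\eqref{eq:local} says that the total is nonnegative. We move charge by four rules.

\begin{itemize}
\item[(R1)] Each common edge takes $2$ from both its ends. A common end edge gives $4$ to its pole. For each red end edge, its chain gives $10$ to the pole.
\item[(R2)] Each link of a regular chain gives $4$ to the chain. For a pole link, the pole gives the chain another $4$.
\item[(R3)] A good port is \emph{bare} if $r'=1$, $b=h=0$, and $c=2$. It is \emph{needy} if also $r=0$. A regular chain is \emph{trivial} if it consists of two common edges and its joint has $\deg^*=2$. From each needy port, follow the directed edges of $H^*$ through trivial chains and bare ports. Stop on entering another chain or reaching another kind of pole. That chain or pole gives $1$ to the needy port.
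\item[(R4)] A good plain joint whose charge is still negative receives $6$ from a block hanging at it. If some such block is not a closed chain, a non-joint in that block pays, as provided by (T2). Otherwise a closed chain pays.
\end{itemize}
Rule (R2) is possible because a blue link of a safe chain is not in $B_\times$. The walks in (R3) end, by~\eqref{eq:cut}. Let $\val(v)$ be the resulting charge of $v$.

\begin{lemma}\label{lem:walk}
At most two walks in (R3) use the same edge. At most one walk stops at a joint through a given edge.
\end{lemma}
\begin{proof}
Let $u$ be a needy port on the walk of an earlier one. Since $u$ has degree three, both chains at $u$ are maximal in its bead. The incoming one is trivial and comes from a bare port $u^-$. By (T1), $u^-$ is the other pole of the bead. If the outgoing chain is trivial too, it cannot end at $u^-$, for that would give a 4-cycle component of $H^*$ on good vertices. So it ends at a non-joint. In both cases the walk stops right after $u$, at a chain or a non-joint.
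\end{proof}

An $H^*$-edge at a joint is \emph{outer} if it leaves the joint's site and does not lie inside an adjacent bead. It is a common edge element, or a blue edge for which the joint pays nothing in (R2).

\begin{lemma}\label{lem:val}
Every vertex has $\val\ge0$, and good joints satisfy the following.
\begin{itemize}
\item A port with one outer edge has $\val\ge4$. With two, it has $\val\ge11$.
\item A hinge has $\val\ge8$. With an outer edge, it has $\val\ge15$.
\item A plain joint with two outer edges and $\deg^*\ge3$ has $\val\ge4$.
\end{itemize}
In (R4), a closed chain pays only if both its end edges are common and its pole has $\deg^*=2$.
\end{lemma}
\begin{proof}
Let $c^+$ count the outgoing common end edges at $v$, and $b_o$ its outer blue edges. Bad vertices are covered by their subsidy. A non-joint keeps at least $3b+2c^++r$ besides its initial $4$, if it has that. A good non-joint has an outgoing edge, so it keeps at least $6$ and can pay in (R4).

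For a good joint, Lemma~\ref{lem:walk} shows that its charge before (R4) is at least
\begin{equation}\label{eq:val}
4+\kappa+4h+3b+4b_o+c+c^++r-2c'-9r'.
\end{equation}
A hinge has $c+r\ge4$, and a port has $c+r\ge2+2h$. This gives the bounds for hinges, for ports with outer edges, and nonnegativity for ports with $b\ge1$ or $h\ge1$. A remaining port with $c\ge3$ has $c^+\ge1$, and $\kappa=1$ if $c=3$, so~\eqref{eq:val} is nonnegative. A bare port pays nothing in (R3). It has $r-1$, and receives $1$ if $r=0$.

A plain joint with $h=0$ has $\val=7(\deg^*-2)+\kappa$. If $h\ge1$ and it has two outer edges, then~\eqref{eq:val} is at least $6$. If a block hanging at it is not a closed chain, then $c+r\ge3$ and $b+c^++c'\ge1$, so~\eqref{eq:val} is at least $-6$.

Otherwise the joint pays nothing in (R2) or (R3), and $c+r=2h$. Its charge is then $4+\kappa+7b+c+6h-2c'-9r'$. Since $b+c+c'\ge2$, this is negative only for $b=c'=0$, $h=1$, $c=2$, where it equals $-6$.
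\end{proof}

Finally, each joint hands its charge to its chain. The \emph{income} of a chain is what it gets from its joints and from (R2). A regular chain owes $10$ per red end edge, at most $2$ per common end edge in (R3), and possibly $6$ in (R4). Non-regular chains are covered by their subsidy. It remains to show that each regular chain can pay.

\subsection{Chains Pay Their Debts}
Fix a regular chain $N$. We count its income in \emph{coins} of value $4$. A link is one coin, a pole link is two, and a joint $v$ holds $\lfloor\val(v)/4\rfloor$ coins.

\begin{lemma}\label{lem:zero}
If $N$ pays in (R3) through the end edge $px$, then it has a link or $x$ holds a coin. If it pays in (R4), then it has two coins.
\end{lemma}
\begin{proof}
In the first situation, $px$ is common and directed towards $x$. If $x$ is a port, it holds a coin. Otherwise a second $H^*$-edge leaves $\hat x$. If it is not a link, it is an exit or the other end edge, and it starts at $x$ by Lemma~\ref{lem:moves}(d). That lemma and the non-triviality of $N$ rule out $\deg^*(x)=2$. So $x$ holds a coin.

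In the second situation, let $x\ne x'$ be the first and last joints. Each of them is a port, and holds a coin, or is plain. In the latter case its site has no exit, and hence has a link. If both are plain, apply~\eqref{eq:cut} to $\hat x\cup\hat x'\cup\{p\}$ to get two distinct links.
\end{proof}

This settles chains without red end edges. Call a head \emph{sealed} if part (a) or (b) of Lemma~\ref{lem:moves} says that it has no exit. Every $H^*$-edge leaving a sealed head is one of its links or ends at its inner pole. The head \emph{owns} the coins of its inner pole and one coin from each of its links.

\begin{lemma}\label{lem:own}
A sealed head owns at least two coins. If it has no link, its inner pole is a port with $\val\ge12$ or a hinge with $\val\ge10$. Any $j$ sealed heads in different hinge-free nodes together own at least $j+1$ coins.
\end{lemma}
\begin{proof}
If a sealed head $A$ has fewer than two links, it has an inner pole $v$, by~\eqref{eq:cut}. Apply~\eqref{eq:cut} to $A\cup\{v\}$. If $A$ has one link, then $v$ is a hinge or has an outer edge, so it holds a coin.

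If $A$ has no link, two $H^*$-edges at $v$ leave $A\cup\{v\}$, and one of them is outgoing. Another outgoing edge at $v$ enters $A$. In~\eqref{eq:val}, the latter adds at least $1$ to the bound $11$ for a port. The two outgoing edges add at least $2$ to the bound $8$ for a hinge.

For the last claim, no coin has more than two owners. So the heads own at least $j$ coins. Equality would mean that all their links run among them and no inner pole has an outer edge. Then no $H^*$-edge leaves the union of the heads and their inner poles, contradicting~\eqref{eq:cut}.
\end{proof}

A sealed head with a link has a blue link. For a port, all links of its head are blue. For a plain joint at a red end edge, there are two links, and at most one is common. We use this only for heads of red end edges.

\begin{lemma}\label{lem:one}
If $N$ has a red end edge, then it has three coins or a hinge with $\val\ge10$.
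\end{lemma}
\begin{proof}
Let $A$ be the head of the red end edge $px$. By Lemma~\ref{lem:own}, we may assume that $A$ has a blue link $g$. A hinge would supply two more coins, so assume that there is none.

If $g$ is a pole link, or one of its ends is a port, there is a coin that $A$ does not own. Otherwise $g$ starts in the right head of node $1$ and ends in the left head of a node $j\ge2$. If $j\ge3$, node $j-1$ has a sealed head, and Lemma~\ref{lem:own} gives three coins. If $j=2$, then by Lemma~\ref{lem:moves}(c) the coins are $g$, the common edge between the two nodes, and the port on it.
\end{proof}

A chain with exactly one red end edge owes at most $12$. Three coins suffice. In the other outcome the hinge pays $10$, and Lemma~\ref{lem:zero} provides a separate coin for (R3). One case remains.

\begin{lemma}\label{lem:two}
If $N$ has two red end edges, its income is at least $20$.
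\end{lemma}
\begin{proof}
Suppose not, so that there are at most four coins. Let $px$ and $qx'$ be the end edges, with sealed heads $A,A'$ and inner poles $v,v'$, where these exist. Lemma~\ref{lem:moves} applies from both ends. Whenever $N^\circ$ consists of sealed heads and joints, \eqref{eq:cut} gives two $H^*$-edges leaving it. We call them \emph{escapes}. An escape that starts in a sealed head is a pole link.

\smallskip\noindent\textbf{Case 1: no hinge and $m=1$.} The node is a bead with ports $x,x'$. The only possible escapes are $xq$ and $x'p$. These two pole links and the two ports give six coins.

\smallskip\noindent\textbf{Case 2: no hinge, $m\ge2$, and no link joins $A$ to $A'$.} Then $A$ and $A'$ own two coins each, and there are no others. Both have blue links, and neither has a pole link. A blue link $g$ of $A$ has no port other than $v'$ as an end. So it joins the right head of node $1$ to the left head of a node $j\ge2$.

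Suppose that $j=2$. The edge element $f$ between the two nodes is then common and has a port as an end. This port must be $v$ or $v'$, and $A$ or $A'$ must own $f$. As $g$ does not end in $A'$, this forces $m=2$, with $x$ plain and both $f$ and $g$ ending at $v'$. Now $A'$ owns two coins at $v'$ and a link, which is too many.

Hence $j\ge3$, and node $j-1$ has a sealed head. The same holds from the other end. By Lemma~\ref{lem:own}, at most three nodes have sealed heads. So there is one middle node $i$ with a sealed head, such that all blue links of $A$ end in node $i+1$ and all those of $A'$ end in node $i-1$. This head owns two coins. They must be links to $A$ or $A'$, and so they are common. Thus $m=3$ and $x'$ is plain. But then $g$ ends in $A'$, a contradiction.

\smallskip\noindent\textbf{Case 3: no hinge, $m\ge3$, and a link $g$ joins $A$ to $A'$.} This link is blue. Either it ends at the port $x'$, giving a coin that no sealed head owns, or node $m-1$ has a sealed right head. Symmetrically, it starts at the port $x$, or node $2$ has a sealed left head. Lemma~\ref{lem:own} gives five coins, unless $m=3$ and both heads of node $2$ are sealed.

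In that situation the sealed heads own four coins, so a pole link would give a fifth. Otherwise the escapes are outer edges at $v$ or $v'$, which gives two coins there. With $g$ and the two coins owned by a head of node $2$, we have five.

\smallskip\noindent\textbf{Case 4: no hinge, $m=2$, and a link joins $A$ to $A'$.} If no blue link does so, both nodes are plain and each has a pole link, giving five coins. So let $g$ be a blue link between them. It is one coin. It has a port $x$ or $x'$ as an end, or else the edge between the nodes is common; this is a second coin. The escapes give two more, and three if one is a pole link.

So both escapes are exits at inner poles, say one of them at $v$. By Lemma~\ref{lem:moves}(b), $g$ ends at the port $x'$. If the other escape is at $v'$, then likewise $g$ starts at the port $x$, which holds a fifth coin. If both escapes are at $v$, the second coin owned by $A'$ is the fifth.

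\smallskip\noindent\textbf{Case 5: there is a hinge $z$.} Two hinges and a link give five coins. If there are two hinges and neither head has a link, the distinct inner poles hold $10$ each. So $z$ is the only hinge.

If $z$ is the inner pole of neither head, $A$ and $A'$ own three further coins. If it is the inner pole of both, each escape is a pole link or an outer edge at $z$, and so adds at least $7$ to the bound $8$ in~\eqref{eq:val}. Thus we may assume that $z$ is the inner pole of $A$ only.

The head $A'$ owns two coins not on $z$. If it has no link, it owns three. Otherwise let $g$ be a blue link of $A'$. If $g$ ends at $z$, then $\val(z)\ge15$, which suffices. If $g$ ends neither at $z$ nor in $A$, the proof of Lemma~\ref{lem:one}, run from $q$, finds three coins not on $z$.

So $g$ joins $A$ to $A'$. If it ends at the port $x'$, that is a fifth coin. Otherwise the right head of node $m-1$ is sealed. For $m\ge3$, this head and $A'$ own three coins not on $z$. For $m=2$, consider the escapes. A pole link gives a fifth coin, and an escape at $z$ gives $\val(z)\ge15$. Otherwise both are at $v'$, and $v'$, $g$, $z$ supply five coins.
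\end{proof}

All final charges are therefore nonnegative. This proves Lemma~\ref{lem:dis}, and with it Theorem~\ref{thm:main}.

\section{Conclusion}
We obtained a $(\frac{13}{11}+\eps)$-approximation for 2-ECSS by constraining only small sets and putting a price on cut vertices. The exponent of the running time is a very large function of $\eps$. We do not know whether the analysis is tight. The coin counts in Lemmas~\ref{lem:one} and~\ref{lem:two} use only one rotation at a time, and longer sequences of rotations are a natural next tool. It would be particularly interesting to reach the ratio $8/7$ obtained for $(1,2)$-TSP in~\cite{BK06}.

\appendix
\section{Proofs for Section~\ref{sec:chains}}
Throughout this appendix, all roots count as connected to each other.

\begin{proof}[Proof of Lemma~\ref{lem:safe}]
The chains with a given pole induce a laminar family on the edges at that pole. So there are $O(\Delta)$ of them, and $O(\Delta n/k)$ chains have an anchor as a pole. At most $n\Delta^{K+k+3}/M$ chains have a pole near a base.

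\emph{Long chains.} We claim that a bead with no anchor as a pole has at most $K+2k\Delta$ interior vertices. We may assume that it lies in the main block or in a block hanging at an anchor $a$. One of its poles, $u$, is a joint, and so lies in a weak set $S$. Outside the interior, there are paths from the two poles to the clique, or to $a$, that are disjoint except at $a$. The path from $u$ meets $\partial S$.

If $\partial S$ avoids the interior, then $S$ contains the interior. Otherwise let $w\in\partial S$ be an interior vertex. The bead has a path between its poles that avoids $w$, so the second path also meets $\partial S$. Hence $\partial S=\{w,a\}$, and $S$ contains the whole interior except for one site. The claim follows.

There are at most $n/K$ minimal long chains. A long chain with at most $K+2k\Delta$ interior vertices contains exactly one of them. Those containing the same one are nested, so there are at most $2k\Delta n/K$ such chains. Any other long chain is minimal, has an anchor as a pole, or is the parent of such a chain. The total is $O(\Delta n/k)$.

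\emph{Separating chains.} By (T3), a chain whose removal disconnects its poles is attached to the part containing the clique, so its poles are hubs. Remove all these chains. They are the edges of a forest on the remaining components. There are $O(n/k)$ components with a root, base, or anchor. Consider any other component of degree one or two in the forest. With the interiors of its incident chains, it forms a free set that has at most two neighbors and contains a hub. This set has more than $K$ vertices, so there are at most $2n/K$ such components. The forest therefore has $O(n/k)$ edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:replace}]
A rootless component of $H'$ that is not inside $N^\circ$ contains a component of $H-N^\circ$. The latter is a component of $H$ or contains both poles. In either case, (a) or (b) gives more than $M$ vertices.

Now let $S\not\subseteq N^\circ$ be small and free in $H'$, with at most one neighbor. By the above it has exactly one neighbor $w$. Let $S_0$ be a component of $H[S\setminus N^\circ]$. Put $T=S_0$ if $S_0$ contains no pole, and $T=S_0\cup N^\circ$ otherwise. We show that $T$ is a small pendant set of $H$ with neighbor $w$, and that $S_0$ has two edges to $w$. Since $T$ determines $S$, the lemma follows. If $S_0$ contains no pole, this is immediate from (F2). Otherwise $|T|\le K+k$, and $T$ contains no base because $N$ is safe.

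Suppose that $S_0$ contains both poles. By (F3), $T$ is pendant and $w\notin N^\circ$. Under (a), $T\subseteq S$, so $T$ is small. Under (b), if $T$ were not small, it would contain a leaf. This leaf is not inside $S_0$, so it would contain $N^\circ$, which (b) excludes. Then (F2) gives the two edges.

Suppose that $S_0$ contains exactly one pole, and let $o$ be the other. As $N$ is safe, a path avoiding $T$ joins $w$ to $o$, and $\partial T\subseteq\{w,o\}$. Assume that $T$ contains an anchor $a$, with leaf $L$. The side of $a$ containing a root or base is not inside $T$. It therefore contains one of $w,o$, and hence both. So $L\subseteq T$. Since $|L|>|S_0|$, the leaf contains $N^\circ$ and also $o$, a contradiction.

Thus $T$ is weak and contains no hub. By (T3), both poles lie in one 2-connected block of $\hat H-N^\circ$, which forces $w=o$. So $T$ is a component of $\hat H-o$. It is small because $o$ is not an anchor. The block gives two edges from $S_0$ to $o$.
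\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
Fix a vertex $z$, and ignore the chain of which it is a joint. The remaining safe chains with $z$ in a used head are nested, say $N_1^\circ\subset N_2^\circ\subset\cdots$. Let $A_i\ni z$ be such a head of $N_i$, chosen to be the head of an end edge if possible. With $A_i$ we associate the exchange from the proof of Lemma~\ref{lem:moves}(a) or (b), but without adding the exit. This partial exchange saves one edge. For the head of an end edge, it is simply the deletion of that edge, whatever its color.

No safe chain consists of one edge and one bead. So the poles of the bead of $A_i$, if it has one, are joints of $N_i$. Consequently, the poles of $N_{i-2}$ lie in $N_{i-1}^\circ\subseteq A_i$. If the partial exchange for $N_i$ adds a link, that link does not touch $N_{i-1}^\circ$, by our choice of $A_i$.

Suppose that there are $2\lambda+1$ such chains. Make $z$ a root, and perform the partial exchanges for $i=1,3,\dots,2\lambda+1$. After the exchange for $N_{i-2}$, that chain leads from one of its poles to the root $z$. It therefore serves as an exit of $A_i$. By (T3), the bead of $A_i$ is still 2-connected.

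By induction and the re-attachment property, no deficient set and no additional pendant set arises inside the outermost chain. Lemma~\ref{lem:replace}(a), applied to that chain, handles all other sets. We have saved $\lambda+1$ edges at the price of one root, contradicting Lemma~\ref{lem:norm}.
\end{proof}
\end{document}
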